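\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\lo}{\lambda_0}
\DeclareMathOperator{\md}{mod}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{keylem}[prop]{Key Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\title[The image of straightening maps]{The image of straightening maps:\\ satellite and non-hyperbolic tuning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the image of the straightening map that Inou and Kiwi associate with an invariant rational lamination. The lamination need not be primitive, hyperbolic or post-critically finite. A map in the model connectedness locus is a straightening if and only if it avoids two explicit obstructions: a parabolic point shared by two small Julia sets, and an extra critical point on a small Julia set. We deduce a characterization of the surjective straightening maps, which include all primitive ones. For hyperbolic laminations the omitted maps lie in an algebraic hypersurface. An example shows that in general they can have interior.
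\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Small copies of the Mandelbrot set $\cM$ come in two kinds. On a primitive copy, the straightening map of Douady and Hubbard takes every value in $\cM$. On a satellite copy it takes every value except $1/4$ \cite{DH,Ha}. In arbitrary degree, Inou and Kiwi \cite{IK} attached a straightening map $\chi:\cR(\lo)\to\cC(T)$ to each invariant rational lamination $\lo$ having an infinite unlinked class. They proved that $\chi$ is injective when $\lo$ is post-critically finite, and they asked for its image. In this paper we find the image for every $\lo$.

\medskip
Here is a short description of the results. Precise statements are in Section~\ref{s:outline}. To tune $\lo$ with a map $P\in\cC(T)$ is to find $f$ with $\chi(f)=P$. Two things can prevent this. Two small Julia sets may be forced to meet at a parabolic point, as at the root of a satellite copy. Or the identifications made by $P$ may bring an additional critical point onto a small Julia set. Theorem~\ref{A} says that nothing else goes wrong. From it we deduce exactly when $\chi$ is onto (Theorem~\ref{B}), and that $\chi$ is onto away from a hypersurface when $\lo$ is hyperbolic (Theorem~\ref{C}). For post-critically finite $\lo$ we thus obtain a bijection from $\cR(\lo)$ to an explicit set. We make no claim about injectivity for other laminations.

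\medskip
Inou and Kiwi conjectured that $\chi$ is a bijection with compact connected domain when $\lo$ is primitive and hyperbolic, and they proved this for disjoint and cubic capture types. Shen and Wang \cite{SW} proved the full conjecture. Wang \cite{W} obtained bijectivity for primitive polynomials with exactly two critical points, one periodic and the other a non-renormalizable Julia critical point. In the satellite setting, particular combinatorics have been treated. Epstein and Yampolsky \cite{EY} intertwined pairs of quadratic polynomials. Inou and Wang \cite{IW} tuned critically periodic unicritical polynomials with polynomials that have no parabolic fixed point. Petersen and Zakeri \cite{PZ} parametrized certain cubic renormalization loci by products of two punctured Mandelbrot sets. Theorem~\ref{A} removes the restrictions on the combinatorics and on the critical points from these existence results.

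Straightening is usually discontinuous \cite{In}, and the satellite parameter loci are not compact. We therefore work in the dynamical plane. Instead of running Thurston's algorithm as in \cite{SW}, we perform a single surgery. Certain puzzle pieces are re-embedded conformally, so that all distortion is moved into escaping sectors. The lemma that does this plays the role of Kahn's distortion bounds \cite{Ka} in \cite{SW}. It rests on boundary interpolation by univalent functions, a classical subject \cite{CHM}. The use of invariant sectors and their quotient annuli comes from \cite{BD,EY}. Critical points with aperiodic combinatorics are first made to escape, and are then brought back by the stretching deformation of \cite{BH}, with uniform bounds. Such critical points are also handled by a limit, of different approximants, in \cite{W}.

\section{Outline of results}\label{s:outline}

We follow the terminology of \cite{IK}, and cite it with the numbering of the arXiv version. Throughout, $m_d(\theta)=d\theta$, and $\lo$ is a $d$-invariant rational lamination with an internal angle system and at least one infinite unlinked class.

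\subsection{Gaps and contacts}
A \emph{leaf} is a pair of distinct equivalent angles. A \emph{gap} is an infinite unlinked class. Unless another lamination is named, these words refer to $\lo$. The components of the complement of the closure $\overline v$ of a gap $v$ are its \emph{holes}. They are bounded by leaves, and collapsing them turns $\overline v$ into a circle. The internal angle system provides coordinates $\pi_v:\overline v\to\mathbb R/\mathbb Z$ on these circles, with
\[
\pi_{m_dv}(d\theta)=\delta(v)\,\pi_v(\theta).
\]
The gap $v$ is \emph{critical} if $\delta(v)>1$. Every gap is eventually periodic, and every cycle of gaps contains a critical one \cite[Proposition 3.7]{IK}. Let $V$ be the finite set of gaps in the forward orbits of the critical gaps.

A class \emph{touches} $v$ if it meets $\overline v$. A \emph{contact} is a $\lo$-class that touches two distinct gaps. The lamination is \emph{primitive} if it has no contacts. A gap touched by a periodic class is periodic, since at most one gap accumulates at an angle from a given side. Hence there are finitely many periodic contacts.

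\subsection{Straightening}
Let $T$ be the reduced mapping schema of $\lo$. We regard a map $P$ in the connectedness locus $\cC(T)$ as a family of monic centered polynomials $P_v$ of degree $\delta(v)$, one for each gap. The polynomial $P_v$ maps the fiber over $v$ to the fiber over $m_dv$. Its filled Julia set in the fiber over $v$ is $K(P,v)$. For rational $\theta\in\overline v$, let $z_P(v,\theta)$ be the landing point of the ray of angle $\pi_v(\theta)$ in that fiber.

Let $f$ be a monic centered polynomial with connected Julia set and $\lambda_f\supset\lo$. The two rays of a leaf cut the plane into two sides. For an unlinked class $L$, the set $K_f(L)$ consists of the points of $K(f)$ that lie on the closed side containing $L$, for every leaf. We have $f(K_f(L))=K_f(m_dL)$. Two such sets have at most one point in common, and it is the landing point of a leaf.

The polynomial $f$ belongs to $\cR(\lo)$ if it restricts to a polynomial-like map $(f:U'_v\to U_{m_dv})_{v\in V}$ with degrees $\delta(v)$ and filled Julia sets $K_f(v)$. Then $\chi(f)$ is the unique map in $\cC(T)$ that is hybrid equivalent to this restriction by a conjugacy taking the rays with angles in $\pi_v^{-1}(0)$ to the access of the zero ray. For every rational $\theta\in\overline v$, this conjugacy takes $R_f(\theta)$ to a curve converging to the prime end $\pi_v(\theta)$ \cite[proof of Lemma 5.4]{IK}.

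\subsection{The image}
For $P\in\cC(T)$, the \emph{combinatorial tuning} $\lambda(P)$ is the equivalence relation generated by $\lo$ and the pairs $\theta,\theta'\in\overline v$ with $z_P(v,\theta)=z_P(v,\theta')$, where $v$ ranges over all gaps. By \cite[Lemma 5.4, Proposition 5.6, Theorem 5.7]{IK}:
\begin{itemize}
\item $\lambda(P)$ is an invariant rational lamination;
\item angles $\theta,\theta'\in\overline v$ are $\lambda(P)$-equivalent only if $z_P(v,\theta)=z_P(v,\theta')$;
\item for $f\in\cR(\lo)$, we have $\lambda_f=\lambda(P)$ if and only if $\chi(f)$ and $P$ have the same rational lamination.
\end{itemize}

\begin{introthm}\label{A}
A map $P\in\cC(T)$ belongs to $\chi(\cR(\lo))$ if and only if the following two conditions hold.
\begin{enumerate}[\rm(a)]
\item If $\theta\in\overline v$ belongs to a periodic contact, then $z_P(v,\theta)$ is repelling.
\item No $\lambda(P)$-class touches both a gap $v\in V$ and a gap $v'\ne v$ with $m_dv'=m_dv$.
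\end{enumerate}
\end{introthm}

\subsection{Surjectivity}

\begin{introthm}\label{B}
The map $\chi$ is onto $\cC(T)$ if and only if no contact touches a gap of $V$. In particular, $\chi$ is onto for every primitive $\lo$, and it is a bijection for every primitive post-critically finite $\lo$.
\end{introthm}

\begin{introthm}\label{C}
Suppose that $m_d$ is injective on every $\lo$-class, as it is when $\lo$ is hyperbolic. There are finitely many pairs $(v,\theta)$ such that $P$ belongs to the image of $\chi$ whenever none of the points $z_P(v,\theta)$ is parabolic or critical. In particular, the maps omitted by $\chi$ lie in an algebraic hypersurface.
\end{introthm}

The hypothesis of Theorem~\ref{C} cannot be dropped (Example~\ref{ex}).

\section{Obstructions to tuning}\label{s:obs}

In this section we show that (a) and (b) are necessary, and we derive Theorems \ref{B} and \ref{C} from Theorem~\ref{A}. Sufficiency occupies the rest of the paper.

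\begin{proof}[Necessity of {\rm(a)} and {\rm(b)}]
Let $P=\chi(f)$, so that $\lambda_f=\lambda(P)$. A periodic contact touches two periodic gaps $v,v'$, and it lands at a common point of $K_f(v)$ and $K_f(v')$. If (a) failed, this point would be parabolic. An attracting petal would then lie in both of these polynomial-like filled Julia sets, which is impossible.

If (b) failed, the continuum $K_f(v')$ would meet $K_f(v)$ and map onto $K_f(m_dv)$. But $K_f(v)$ is a component of $f^{-1}(K_f(m_dv))$. So $K_f(v')\subset K_f(v)$, which is again impossible.
\end{proof}

Join each $\lo$-class to the gaps that it touches. The resulting graph is a forest, by unlinkedness. Each arc complementary to a class contains at most one gap touched by that class. Hence, if $m_d$ is injective on a class, the gaps that it touches have distinct images. If a $\lambda(P)$-class $A$ touches gaps $v\neq v'$, the definition of $\lambda(P)$ gives a path without repetitions
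\begin{equation}\label{e:path}
v=w_0,\ A_1,\ w_1,\ \dots,\ A_k,\ w_k=v',\qquad A_i\subset A,
\end{equation}
in this forest. Each $A_i$ is a contact.

\begin{proof}[Proof of Theorem~\ref{B}]
If no contact touches a gap of $V$, then (a) is vacuous and (b) holds by \eqref{e:path}. Injectivity in the post-critically finite case is \cite[Theorem B]{IK}.

Conversely, suppose that a contact touches a gap of $V$. If its orbit contains a critical class, then $\cR(\lo)$ is empty \cite[Proposition 5.10]{IK}. Otherwise its orbit contains a periodic contact, which touches a cycle of gaps. Choose a critical gap $v$ in this cycle. Put $P_v(z)=z^{\delta(v)}+c$, and use power maps over all other periodic gaps. The return map to the fiber over $m_dv$ has the form $z^D+c$.

Some periodic contact touches $m_dv$, at an internal angle $t$. Let $c$ be the landing point of the parameter ray of angle $t$ in the family $z^D+c$. Then the dynamic ray of angle $t$ lands at a parabolic point \cite{EMS}. Over the non-periodic critical gaps, choose successively unicritical polynomials with critical values in the filled Julia set. The resulting $P\in\cC(T)$ violates (a).
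\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Condition (a) involves finitely many rays. Suppose that (b) fails. The image of \eqref{e:path} under $m_d$ is a closed walk in a forest, so it backtracks. By hypothesis $m_dw_{i-1}\ne m_dw_i$ for all $i$. Hence $m_dA_i=m_dA_{i+1}$ for some $i$.

The classes $A_i$ and $A_{i+1}$ then give two distinct internal angles of $w_i$ that have the same image and the same landing point. So $w_i$ is a critical gap, and this landing point is critical. Moreover, $A_i$ contains the endpoints of the hole of $w_i$ in which $v$ lies. There are finitely many such holes with $w_i$ critical and $v\in V$.

Finally, each of the conditions obtained forces a parabolic point of bounded ray period, or a critical orbit of bounded length. These are proper algebraic conditions.
\end{proof}

\begin{exam}\label{ex}
Consider a segment with consecutive vertices
\[
v_2,\ x_2,\ u,\ x_1,\ v_1,\ y,\ w,\ c,
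\]
with local degree two at $u,v_1,c$, and with dynamics
\[
u\mapsto u,\quad v_1\leftrightarrow v_2,\quad x_1\leftrightarrow x_2,\quad y\mapsto x_2,\quad w\mapsto u,\quad c\mapsto x_1 .
\]
Let the edges at $u$ make angles $1/3$ and $2/3$, pull these back to $w$, and let the other angles be $1/2$. This is an expanding Hubbard tree, so it is realized by a post-critically finite quartic polynomial \cite{Po}.

Use the names $u,v_1,v_2,w$ also for the gaps of its lamination $\lo$. Then $V=\{u,v_1,v_2\}$ and $\cC(T)=\cM\times\cM$. The critical class at $c$ touches no gap of $V$, so $\cR(\lo)\neq\emptyset$ by \cite[Proposition 5.10]{IK}.

Suppose that the rays $1/3$ and $2/3$ of $P_u$ land together. In $w$ these are the internal angles of $c$ and $y$, so $\lambda(P)$ merges the classes of $c$ and $y$. The same happens in the second preimage of $u$ attached at $c$. The merged class therefore touches both $v_1$ and another preimage of $v_2$, and (b) fails.

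Thus $\chi$ omits the product of the $1/2$-limb with $\cM$, and in particular the hyperbolic map $(z^2-1,z^2)$. So the assertion in \cite[Theorems C and 5.2]{IK} that all hyperbolic maps are in the image needs an extra hypothesis when there are Julia critical points. We do not use those two theorems.
\end{exam}

\section{Yoccoz puzzles}\label{s:puzzle}

From now on $P$ satisfies (a) and (b), and $\lambda=\lambda(P)$. We assume that $\lo$ is non-trivial, since otherwise $\chi$ is conjugation by a rotation. Here we choose a polynomial with lamination $\lambda$, together with a puzzle on which the surgery can be done.

\subsection{The model}
We need three known results.
\begin{enumerate}[\rm(i)]
\item Every invariant rational lamination is the lamination of a polynomial without neutral cycles (\cite{K1}, \cite[Theorem 5.17]{IK}).
\item For such a polynomial, the impression of a rational angle is a single point \cite{K2}. Hence a Julia point that is not preperiodic lies only in impressions of irrational angles. It lies on the same side of each leaf as these angles.
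\item Let $Y$ be a full continuum, invariant under a polynomial $h$, that is a component of $h^{-1}(h(Y))$. Suppose that $Y$ contains the immediate basins of all its attracting and parabolic points. Then $Y$ is the filled Julia set of a polynomial-like restriction of $h$ \cite[Theorem B]{BOPT}.
\end{enumerate}

Fix a polynomial $f_*$ without neutral cycles and with $\lambda_{f_*}=\lambda$. Write $K_v=K_{f_*}(v)$, and let $R_*(\theta)$ denote its rays.

\begin{lem}\label{l:model}
The polynomial $f_*$ belongs to $\cR(\lo)$.
\end{lem}

\begin{proof}
Let $v\in V$. By (b) and \cite[Proposition 3.7(iv)(e)]{IK}, every point of $K_{m_dv}$ has exactly $\delta(v)$ preimages in $K_v$, counted with multiplicity. By continuity of roots, $K_v$ is open in $f_*^{-1}(K_{m_dv})$, so it is a component of this set. A Fatou component that meets $K_v$ crosses no leaf, so it lies in $K_v$. Apply (iii) to the return maps of the periodic gaps, and pull back.
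\end{proof}

Thus $P_*=\chi(f_*)$ is defined, and it has the same rational lamination as $P$. Let $\psi_v$, defined on $U_v$, be the hybrid conjugacy from $(f_*:U'_v\to U_{m_dv})_{v\in V}$ to $P_*$.

\subsection{Avoiding parabolic points}
Let $\Pi$ be the union of the $\lambda$-classes of the periodic angles $\theta\in\overline v$, $v\in V$, for which $z_P(v,\theta)$ is parabolic. This is a finite invariant set. It contains no contact. Indeed, by (a), none of the $\lo$-classes that touch $v$ inside such a $\lambda$-class is a contact, so the $\lambda$-class is their union.

A finite invariant union $\Theta^0$ of non-trivial periodic $\lo$-classes defines a Yoccoz puzzle for $f_*$, cut out by the leaves of $\lo$ in $m_d^{-k}(\Theta^0)$ and by equipotentials \cite[Section 4]{IK}. Let $N_k(v)$ be its closed piece of depth $k$ associated with $v$.

\begin{prop}\label{p:gen}
One can choose $\Theta^0$ disjoint from $\Pi$ so that $\bigcap_kN_k(v)=K_v$ for all $v\in V$.
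\end{prop}

The following lemma is a variant of \cite[Lemma 8.2]{IK}. The descent on degrees that comes after it is similar to the one in \cite[Section 3]{SW}.

\begin{lem}\label{l:GM}
Let $\mu$ be a non-trivial invariant rational lamination with no periodic contact, in which no critical class touches a periodic gap. Then $\mu$ has infinitely many non-trivial periodic classes.
\end{lem}

\begin{proof}
Suppose not, and realize $\mu$ by a polynomial without neutral cycles. Pass to an iterate, of degree $D$, that fixes all angles in non-trivial periodic classes. Let the $D-1$ fixed angles form $n$ classes, $m$ of them non-trivial. Then $n+m\le D-1$.

Every repelling fixed point is the landing point of a fixed ray. So there are $D-n\ge m+1$ attracting fixed points. Any two are separated by fixed rays \cite{GM}. By (ii), applied on the boundaries of their basins, they correspond to distinct fixed unlinked classes. These are gaps, since finite unlinked classes are wandering.

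Each of these gaps has a boundary leaf. The leaf never collapses under iteration, so the gap touches a non-trivial periodic class. There are only $m$ such classes. Hence one of them touches two gaps, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gen}]
Consider the sets $\Theta^0$ that avoid $\Pi$ and contain all periodic contacts. The puzzle leaves generate an invariant rational lamination $\lambda_1\subset\lo$ \cite[Proposition 4.7]{IK}. Let $p$ be a common period of the periodic gaps of $\lo$. For such a gap $v$, let $L(v)$ be the gap of $\lambda_1$ containing it, and let $D(v)$ be the degree of $m_d^p$ on $L(v)$. Choose $\Theta^0$ to minimize $\sum D(v)$.

We claim that $L(v)=v$. Otherwise $\lo$ induces a non-trivial $D(v)$-invariant rational lamination $\mu$ on the circle $\overline{L(v)}/\lambda_1$ \cite[Section 5.1]{IK}. By Lemma~\ref{l:model} and \cite[Proposition 5.10]{IK}, no critical class of $\lo$ touches a periodic gap, and $\mu$ inherits this property. A periodic contact of $\mu$ would come from a periodic contact of $\lo$ separating two gaps inside $L(v)$. This is impossible, since such a contact is a class of $\lambda_1$.

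By Lemma~\ref{l:GM}, some periodic $\lo$-class outside $\Pi$ separates $L(v)$. Adding its orbit to $\Theta^0$ makes $L(v)$ strictly smaller. This lowers $D(v)$, because backward orbits of the return map are dense in $L(v)$. None of the other degrees increases. This proves the claim.

By \cite[Proposition 4.5]{IK}, the set $N(v)=\bigcap_kN_k(v)$ is a full continuum containing $K_v$, and $f_*(N(v))\subset N(m_dv)$. Suppose that $v$ is periodic and $N(v)\ne K_v$. Then $\partial N(v)\setminus K_v$ is uncountable, so it contains a Julia point $z$ that is not preperiodic. By (ii), $z$ lies in the impression of an irrational angle that no puzzle leaf separates from $v$. This angle belongs to $L(v)=v$. So $z\in K_v$, a contradiction.

For non-periodic $v$, the equality follows by induction, since $K_v$ is a component of $f_*^{-1}(K_{m_dv})$.
\end{proof}

\subsection{Nests}
Let $Z$ be the set of landing points of $\Theta^0$. Put $Z_n=f_*^{-n}(Z)$, and let $\Theta_n$ be the set of all angles landing at $Z_n$. Write $\Theta=\Theta_0$.

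From now on, a \emph{piece} of depth $n$ is a component of the complement of the closed rays with angles in $\Theta_n$. Pieces are thus open and unbounded. The points of $Z_n$ on the boundary of a piece are its \emph{tips}. A \emph{corner} is the germ of a sector between consecutive rays at a tip.

A \emph{nest} is a decreasing sequence of pieces, one of each depth. The map $f_*$ acts on nests. A nest is \emph{critical} if all its pieces contain a critical point. Corners, and rational angles outside $\bigcup\Theta_n$, determine eventually periodic nests. Hence the pieces of a nest that is not eventually periodic have a ray of irrational angle in common.

We call a nest \emph{rigid} if it is of one of the following types.
\begin{enumerate}[\rm I.]
\item All its pieces meet $K_v$, for some $v\in V$.
\item It is the nest of a periodic corner, or lies in the orbit of an eventually periodic critical nest, and its orbit contains no nest of type I.
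\item It lies in the orbit of a critical nest and is eventually mapped to a nest of type I, but is not of type I.
\end{enumerate}
Rigid nests map to rigid nests, and only finitely many are of type II or III. A critical nest that is not rigid is called \emph{free}. A free nest is not eventually periodic. A piece is called rigid, free, or of a given type if it belongs to such a nest.

We replace $Z$ by $Z_N$ for a large $N$ and renumber the depths. By Proposition~\ref{p:gen} we may then assume the following.
\begin{itemize}
\item Every critical point in $\bigcup Z_n$ belongs to $Z$.
\item A piece meets at most one $K_v$, $v\in V$. If it meets $K_v$, its part below some fixed potential lies in $U'_v$.
\item The nests that are free or of type II or III have distinct pieces of depth $0$, and these pieces meet no $K_v$, $v\in V$.
\item The closures of the free pieces meet no $K_v$, $v\in V$.
\end{itemize}
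For the last item, note that a point of $K_v$ in the closures of all pieces of a nest forces the nest to be of type I or to be the nest of a corner.

Every piece of depth $1$ with a periodic tip is of type I or II. Every piece containing a critical point is rigid or free.

\begin{lem}\label{l:III}
A critical point $c$ in a nest of type III is the landing point of a rational ray.
\end{lem}

\begin{proof}
Suppose not. If $c$ is a Julia point, it is a limit of pairs of distinct escaping points with equal images. So it lies in the impressions of angles $t\neq t'$ with $dt=dt'$. If $c$ is a Fatou point, we obtain such angles from two non-preperiodic boundary points of its component that have the same image.

By (ii), $c\in K_{f_*}(L)$ for an unlinked class $L$ containing $t$ and $t'$. The class $L$ is not a critical gap, because the nest is not of type I. So $L$ is finite. Some iterate $f_*^k(c)$ lies both in $K_{f_*}(m_d^kL)$ and in a set $K_v$. It is therefore the landing point of a leaf, a contradiction.
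\end{proof}

A rational angle is \emph{tame} if it belongs to $\bigcup\Theta_n$ or its nest is eventually mapped to a rigid nest. A tame angle is \emph{rigid} if the orbit of its ray never enters a non-rigid piece of depth $1$. The following angles are rigid:
\begin{itemize}
\item the angles in $\Theta_1$, and the rational angles in $\overline v$ for $v\in V$;
\item the rational angles whose nest is rigid;
\item the angles of $\Theta_{n+1}$ in the closure of a rigid piece of depth $n\geq1$.
\end{itemize}
In particular, the orbit of a tame angle contains a rigid angle.

\subsection{Escaping sectors}
Write B\"ottcher coordinates as $\exp(2\pi(r+it))$, and call $r$ the potential. The \emph{B\"ottcher identity} between two dynamical planes is the map that preserves $(r,t)$.

Let $k(\theta)$ be the preperiod of $\theta$. Take a small $\rho>0$, less than the distance between any two angles of $\Theta_1$, and put
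\[
a(t)=\min\Big\{\rho,\ \min_{\theta\in\Theta}2^{k(\theta)}|t-\theta|\Big\}.
\]
Then $a(dt)\le d\,a(t)$. Moreover $a(dt)\le d\,a(t)/2$, unless $t$ is within distance $\rho$ of a periodic angle of $\Theta$.

Let $S^-\supset S\supset S^+$ be the forward invariant regions
\[
r>\tfrac34a(t),\qquad r>a(t),\qquad r>\tfrac54a(t).
\]
Put $E=\C\setminus S$ and $E_1=f_*^{-1}(E)\subset E$. For a piece $X$ of depth $0$, removing the closures of the three regions leaves Jordan domains $X^-\subset X^0\subset X^+$. For a piece $Y$ of depth $1$ that maps onto $X$, let $Y^-\subset Y^0\subset Y^+$ be their preimages in $Y$. The inequalities for $a$ give:
\begin{equation}\label{e:inside}
\text{if $Y$ has depth $1$ and no periodic tip, then } \overline{Y^+}\cap S^-=\emptyset .
\end{equation}
We take $\rho$ so small that $X^+\subset U'_v$ whenever $X$ meets $K_v$.

Let $q$ be a common period of the periodic angles in $\Theta$. At a periodic point $y\in Z$, let $\gamma_y$ be the germ of $f_*^q$. At the other points $y\in Z_1$, let $\gamma_y$ be the lift of $\gamma_{f_*(y)}$ that preserves each ray landing at $y$. These repelling germs preserve all the regions just defined. For a corner $\sigma$ of a piece $Y$ of depth $1$, the quotients of the corresponding ends of $Y^0$ and $Y^+$ by $\gamma_y$ are annuli $A_\sigma\Subset A^+_\sigma$.

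\section{Displacing distortion}

The next lemma realizes a prescribed Beltrami coefficient on a thin subset of the disk, without moving the boundary. It will be used both in the surgery and in the a priori bounds.

\begin{keylem}\label{key}
Given distinct points $q_1,\dots,q_m\in\partial\D$, there is $\eta_0>0$ with the following property. Let $Q\subset\D$ accumulate on $\partial \D$ only at the points $q_i$, and non-tangentially. Let $A\subset\D$ be compact, and let $k<1$ and $\eta>0$.

Then there is $K$ such that, for every Beltrami coefficient $\nu$ supported in $A$ with $\|\nu\|_\infty\le k$, some $K$-quasiconformal homeomorphism $\Psi$ of $\overline\D$ satisfies:
\begin{enumerate}[\rm(1)]
\item $\Psi$ is the identity on $\partial\D$, and has Beltrami coefficient $\nu$ on $Q$;
\item if $z\in Q$ and $|\Psi(z)-q_i|<\eta_0$, then $|z-q_i|<\eta$.
\end{enumerate}
\end{keylem}

\begin{proof}
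Adding a point if necessary, we assume that $m\ge2$ and that the points are in cyclic order. For distinct points $p_1,\dots,p_m$ of the circle, put
\[
\phi_p(z)=z\prod_{i=1}^m(1-\bar p_iz)^{-2/m},\qquad\text{so that}\qquad
\frac{z\phi_p'(z)}{\phi_p(z)}=\frac1m\sum_{i=1}^m\frac{1+\bar p_iz}{1-\bar p_iz}.
\]
The last function has positive real part in $\D$ and is imaginary on the circle. Hence $\phi_p$ maps $\D$ conformally onto the plane minus $m$ radial half-lines, spaced at equal angles $2\pi/m$. The point $p_i$ corresponds to infinity in one of the $m$ sectors between them, which we call the $i$th sector. Choose $\eta_0$ so that $\phi_q$ maps the $\eta_0$-neighborhood of $q_i$ in $\D$ into the $i$th sector, outside the unit disk.

Enlarge $Q$ to a Jordan domain that contains $A$ and is bounded by smooth arcs $\Gamma_i$ from $q_i$ to $q_{i+1}$, transverse to the circle. Let $w$ be the quasiconformal self-map of $\D$ with coefficient $\nu$ that fixes $0$ and $1$. Put $p_i=w(q_i)$. After reflection, the maps $w$ belong to a compact family of maps that are conformal in a fixed neighborhood of the closed arcs $\Gamma_i$.

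Let $c$ have small modulus $\epsilon$, and choose its argument so that multiplication by $c$ sends each sector of $\phi_p$ to the corresponding sector of $\phi_q$. By compactness, we can fix $\epsilon$ independently of $\nu$ so that $c\,\phi_p(\D)\subset\phi_q(\D)$. Define
\[
\Psi=\phi_q^{-1}\circ(c\,\phi_p)\circ w\qquad\text{on }\overline Q .
\]
This map has coefficient $\nu$. If $|\Psi(z)-q_i|<\eta_0$, then $\phi_p(w(z))$ lies in the $i$th sector and has modulus at least $1/\epsilon$. So (2) holds when $\epsilon$ is small enough.

The function $\phi_p^{-m/2}$ is a conformal coordinate at $p_i$. Therefore the formula for $\Psi$ extends conformally across $q_i$, fixes $q_i$, and preserves the circle nearby. In particular, $\Psi(\Gamma_i)$ is a smooth arc transverse to the circle.

Consider the map that equals $\Psi$ on $\Gamma_i$ and the identity on the arc of $\partial\D$ from $q_i$ to $q_{i+1}$. It is a bi-Lipschitz map between piecewise smooth Jordan curves without cusps, and its constants are uniform by compactness. It extends to a uniformly bi-Lipschitz map between the enclosed domains \cite{Tu}. These extensions complete the definition of $\Psi$.
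\end{proof}

\section{Surgery}

In this section we construct the tuning, except that the critical points of the free nests escape to infinity.

\begin{prop}\label{p:g}
There is a monic centered polynomial $g$ of degree $d$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The rays with tame angles land, and $\lambda$-equivalent tame angles land together. On $\bigcup\Theta_n$ the landing relation equals $\lambda$. We therefore use the same names for the pieces of $g$ as for those of $f_*$.
\item Each free piece of depth $1$ contains exactly one critical point. Its critical value has B\"ottcher coordinates $(\frac78a(t),t)$, where $t$ is an irrational angle in all pieces of the image nest. Every other critical point lies in the set $\cK$ formed by $Z$ and the points whose orbits stay in the sets $\overline{Y^0}$, with $Y$ rigid of depth $1$.
\item For $v\in V$ there are quasiconformal embeddings $\zeta_v,\zeta'_v$ of a neighborhood of $K(P,v)$ in $\C$ such that
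\[
g\circ\zeta'_v=\zeta_{m_dv}\circ P_v
\]
near $K(P,v)$. On $K(P,v)$ we have $\zeta_v=\zeta_v'$, and $\bar\partial\zeta_v=0$ almost everywhere. The set $\hat K_v=\zeta_v(K(P,v))$ lies in $\cK$ and avoids the closures of the free pieces of depth $1$.
\item For rational $\theta\in\overline v$, $v\in V$, the curve $\zeta_v^{-1}(R_g(\theta))$ converges to the prime end $\pi_v(\theta)$. Some homeomorphism $\C\setminus K_v\to\C\setminus\hat K_v$ equals the B\"ottcher identity near infinity and on all these rays.
\end{enumerate}
\end{prop}

We first define a quasiregular map $F_0$ with the right topology. Then we choose a conformal structure on $E$, and finally we correct $F_0$ so that it preserves this structure.

\subsection{Grafting $P$}
Let $b$ be the B\"ottcher identity from the basin of infinity of $P_*$ to that of $P$. The points $\psi_v(Z_1\cap K_v)$, $v\in V$, form a finite forward invariant set $Z^*$ for $P_*$. Let $\Theta^*_v$ be the set of angles landing at $Z^*$ in the fiber over $v$. The rays of $P$ with these angles land in the same pattern. They land at eventually repelling points, because $\Theta^0$ avoids $\Pi$.

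Let $\Omega_v$ be the union of the sets $Y^-$, where $Y$ has depth $1$ and meets $K_v$. It contains $K_v\setminus Z_1$. Near a point $y\in Z_1\cap K_v$, its complement is a union of closed $\gamma_y$-invariant sectors that meet $K_v$ only at $y$. The images of these sectors under $\psi_v$ stay at bounded hyperbolic distance from rays landing at $\psi_v(y)$. Hence, for small $\epsilon$, the forward invariant region
\[
B=\big\{\,r\ge\epsilon\min\{1,\operatorname{dist}(t,\Theta^*_v)\}\,\big\}
\]
contains a neighborhood of the complement of $\psi_v(\Omega_v)\cup Z^*$ in each fiber.

The restriction $b|_B$ extends to a fiberwise quasiconformal homeomorphism $\Phi$ that conjugates $P_*$ to $P$ near $Z^*$. To see this, consider first a periodic point of $Z^*$. Each sector of the complement of $B$ there has an annulus as its quotient by the dynamics, and the same is true for $P$. Extend the boundary values of $b$ to diffeomorphisms between these annuli, in the isotopy classes whose lifts agree with $b$ on both sides. Then lift to the preperiodic points, where the local degrees of $P_*$ and $P$ agree. What remains is a finite union of Jordan domains with piecewise smooth boundaries, over which we extend arbitrarily.

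Put $\omega_v=\psi_v^{-1}\circ\Phi^{-1}$, and define
\[
G_v=\omega_{m_dv}\circ P_v\circ\omega_v^{-1}\ \text{ on }U_v',\qquad
\kappa_v=\omega_v\circ b\circ\psi_v\ \text{ on }U_v\setminus K_v .
\]
The map $G_v$ equals $f_*$ outside a compact subset of $\Omega_v$. The maps $\kappa_v$ conjugate $f_*$ to $G_v$ off the small Julia sets. Each $\kappa_v$ is the identity outside $\Omega_v$, and we extend it by the identity to $\C\setminus K_v$.

\subsection{The map $F_0$}
Let $Y$ be a piece of depth $1$, and let $X=f_*(Y)$. We modify $f_*$ on a compact subset of $Y^0$ as follows.
\begin{itemize}
\item If $Y$ meets $K_v$, $v\in V$, put $F_0=G_v$.
\item If $Y$ is of type III, put $F_0=\tau\circ f_*$, where $\tau$ is a compactly supported diffeomorphism of $X^0$, chosen in Lemma~\ref{l:rays}.
\item If $Y$ is free, choose an irrational angle $t$ in all pieces of the image nest. Let $F_0:Y^0\to X^0$ be a quasiregular branched covering with a single critical point, and with critical value $(\frac78a(t),t)$.
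\end{itemize}
Elsewhere, put $F_0=f_*$. By \eqref{e:inside} and the definition of $\Omega_v$, we have $F_0=f_*$ on $S^-$. This also holds near $Z_1$, and $F_0^{-1}(E)=E_1$.

For rigid $\theta$, let $\hat R(\theta)$ be the curve that agrees with $R_*(\theta)$ in $S$ and is continued by lifting, according to the rule $F_0(\hat R(\theta))=\hat R(d\theta)$.

\begin{lem}\label{l:rays}
The maps $\tau$ can be chosen so that the curves $\hat R(\theta)$ land, two of them land together exactly when their angles are $\lambda$-equivalent, and the critical values of the pieces of type III are among their landing points.
\end{lem}

\begin{proof}
For angles in $\Theta_1$, and for rigid angles in pieces of type II, we have $\hat R(\theta)=R_*(\theta)$.

For rigid angles in a piece that meets $K_v$, we have $\hat R(\theta)=\kappa_v(R_*(\theta))$. If $R_*(\theta)$ lands outside $K_v$, then $\kappa_v$ is a homeomorphism near the landing point. Otherwise $\psi_v(R_*(\theta))$ is an eventually periodic curve. It stays at bounded hyperbolic distance from a rational ray of $P_*$. Then $\hat R(\theta)$ lands at the image under $\omega_v$ of the landing point of the corresponding ray of $P$. Since $P$ and $P_*$ have the same lamination, the assertion holds in pieces of type I.

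For type III we use induction on the time that the nest takes to reach type I. By Lemma~\ref{l:III}, the distinct critical values $y_i$ of $f_*:Y\to X$ are landing points of rigid rays $R_*(\theta_i)$. The curves $\hat R(\theta_i)$ are already defined. They cross $\partial X^0$ at the same points as these rays, and they have distinct landing points.

Choose a homeomorphism of $\overline{X^0}$ that fixes the boundary and maps each closed arc $\overline{R_*(\theta_i)\cap X^0}$ to the corresponding arc of $\hat R(\theta_i)$. Let $\tau$ be a compactly supported diffeomorphism isotopic to it relative to the boundary and the $y_i$.

Let $\theta,\theta'$ be rigid angles in $\overline Y$. By induction, there is a homeomorphism $\tau_1$ that matches the same arcs, and also those with angles $d\theta$ and $d\theta'$. Apply Alexander's trick in the disk cut along the arcs $R_*(\theta_i)$. It shows that $\tau_1$ is isotopic to $\tau$ relative to the boundary and the $y_i$. Lifting this isotopy gives a homeomorphism of $\overline{Y^0}$ that fixes the boundary and takes $R_*(\theta),R_*(\theta')$ to $\hat R(\theta),\hat R(\theta')$.
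\end{proof}

\subsection{A conformal structure}
Let $\cD$ be the union of the sets $\overline{Y^0}$, with $Y$ rigid of depth $1$. We define a bounded conformal structure $\mu_0$ on $E$.
\begin{itemize}
\item In a piece of depth $0$ that meets $K_v$, it is the image of the standard structure under $\omega_v$.
\item On $Y^0$, for $Y$ of depth $1$ and type III, it is $F_0^*\mu_0$, defined inductively.
\item Elsewhere it is the standard structure.
\end{itemize}
Then $F_0^*\mu_0=\mu_0$ on $\cD$.

The remaining pieces must be re-embedded conformally, and for this there must be room at their tips. Making room changes the structure at the periodic tips, and so changes the amount of room needed. The next lemma resolves this by making the change on a set of small area.

\begin{lem}\label{l:room}
There is a bounded conformal structure $\mu$ on $E$ with the following properties. It equals $\mu_0$ at the points whose $F_0$-orbits stay in $\cD$, and $F_0^*\mu=\mu$ on $\cD$. It is $\gamma_y$-invariant near each $y\in Z_1$. For each corner $\sigma$ of a non-rigid piece of depth $1$,
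\begin{equation}\label{e:room}
\md(A_\sigma,F_0^*\mu)<\md(A^+_\sigma,\mu).
\end{equation}
\end{lem}

\begin{proof}
We define $\gamma_y$-invariant structures $\nu_y$ on $E$ near the points $y\in Z_1$, by induction on the preperiod. Near a periodic point, $E$ coincides with $\cD$, and we put $\nu_y=\mu_0$. At the other points, let $\nu_y$ be $F_0^*\nu_{F_0(y)}$ on $E_1$, and the standard structure elsewhere.

Define $\mu_\epsilon$ on $E\setminus\cD$ to be $\nu_y$ in the disk of radius $\epsilon$ about each non-periodic $y\in Z_1$, and $\mu_0$ outside these disks. At a point of $\cD$, pull this structure back along the orbit from its first exit out of $\cD$. If the orbit never exits, use $\mu_0$. Since $F_0$ preserves $\mu_0$ on $\cD$, the structures $\mu_\epsilon$ are bounded uniformly in $\epsilon$. They have all the required properties except perhaps \eqref{e:room}.

The points whose first exit lies in one of the disks form sets that decrease to a countable set as $\epsilon\to0$. Thus $\mu_\epsilon\to\mu_0$ in measure. At a periodic point $y$, the structure $\mu_\epsilon$ is invariant in a neighborhood independent of $\epsilon$. So it converges in measure to $\nu_y$ on the quotient of $E$ by $\gamma_y$.

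The same follows at the other points $y$ by induction. Indeed, near such a point, $\mu_\epsilon$ is a pull-back on $\cD$ and equals $\nu_y$ off $\cD$.

Let $\sigma$ be a corner of a non-rigid piece. Its tip $y$ is not periodic. Moduli are continuous under convergence in measure of uniformly bounded structures. Therefore
\[
\md(A_\sigma,F_0^*\mu_\epsilon)\longrightarrow\md(A_\sigma,\nu_y)<\md(A^+_\sigma,\nu_y)=\md(A^+_\sigma,\mu_\epsilon).
\]
Take $\mu=\mu_\epsilon$ with $\epsilon$ small.
\end{proof}

\begin{lem}\label{l:H}
For each non-rigid piece $Y$ of depth $1$, there is a quasiconformal homeomorphism $H$ of $Y^+$, equal to the identity on the boundary, such that $H^*\mu=F_0^*\mu$ on $Y^0$.
\end{lem}

\begin{proof}
By \eqref{e:room}, for each corner $\sigma$ we can map $(A_\sigma,F_0^*\mu)$ conformally onto a round, compactly contained subannulus of $(A_\sigma^+,\mu)$. Extend this map to a quasiconformal homeomorphism of $A^+_\sigma$ that is isotopic to the identity relative to the boundary. It lifts to the end of $Y^+$, as a map equal to the identity on both sides.

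Cut these lifts off away from the tips, using the extension theorem for quasiconformal maps \cite[II.8]{LV}. We obtain a quasiconformal homeomorphism $H_1$ of $Y^+$, equal to the identity on the boundary. The structures $H_1^*\mu$ and $F_0^*\mu$ agree on $Y^0$ outside a compact subset of $Y^+$.

Identify $(Y^+,H_1^*\mu)$ conformally with $\D$. Since $A_\sigma\Subset A^+_\sigma$, the set $Y^0$ approaches the tips non-tangentially. The Key Lemma gives a map $H_2$, equal to the identity on the boundary, with $H_2^*H_1^*\mu=F_0^*\mu$ on $Y^0$. Put $H=H_1\circ H_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:g}}
Extend the maps $H$ by the identity to the whole plane, and put $F=F_0\circ H^{-1}$. Then $F=F_0$ on the rigid pieces of depth $1$, and $F=f_*$ on $S^-$. Moreover, $F$ preserves $\mu$ on $F^{-1}(E)=H(E_1)\subset E$.

Take $\mu$ at the points that never leave $E$. At all other points, pull back the standard structure of $S$. This structure is $F$-invariant. It is bounded, since an orbit visits $E\setminus F^{-1}(E)$ at most once. Integrating it gives a quasiconformal map $\xi$ such that $g=\xi\circ F\circ\xi^{-1}$ is a monic centered polynomial, and $\xi$ is the B\"ottcher identity on $S^-$.

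Property (2) holds by construction. The escaping critical values lie on irrational rays, so no rational ray of $g$ meets a precritical point. For rigid angles, $R_g(\theta)=\xi(\hat R(\theta))$. Properties (3) and (4) hold with
\[
\zeta_v=\xi\circ\omega_v,\qquad \zeta_v'=\xi\circ H\circ\omega_v,
\]
and with the homeomorphism $\xi\circ\kappa_v$. Here we use that $F_0=G_v$ near $\omega_v(K(P,v))$, and that $H$ is the identity on this set.

It remains to prove (1). We show by induction that the landing relation of $g$ on $\Theta_n$ equals $\lambda$. For $n=1$ this follows from Lemma~\ref{l:rays}. Assume it for $n$, and consider the angles of $\Theta_{n+1}$ in a piece $Y$ of depth $n$. The degree of $Y$ over its image $X$ is determined by the angles, so it is the same for $g$ and $f_*$. There are three cases.
\begin{itemize}
\item If the degree is one, both relations are pulled back from $X$.
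\item If $Y$ is rigid, the angles are rigid, and Lemma~\ref{l:rays} applies.
\item Otherwise $Y$ is free. For both maps, all its critical values lie in the same piece $X'\subset X$ of depth $n$. Consider two rays of $\Theta_n$ that land together in $X$. Their side that does not contain $X'$ lifts univalently. So the pairing of their preimages depends only on the covering $\partial Y\to\partial X$, which is determined by the angles.
\end{itemize}

Finally, consider $\lambda$-equivalent tame angles outside $\bigcup\Theta_n$. They have a common nest. Let $k$ be the first time at which the orbit of this nest is rigid. The earlier nests are eventually periodic and not rigid, so they are not critical. Hence $g^k$ is univalent on a deep piece of the nest. The two image rays land together by Lemma~\ref{l:rays}, and therefore so do the original rays. \qed

\section{A priori bounds}

We now return the escaping critical points to the filled Julia set, without disturbing the dynamics on $\cK$.

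\begin{prop}\label{p:f}
There are a monic centered polynomial $f$ of degree $d$ with connected Julia set, and quasiconformal homeomorphisms $u,u'$ of $\C$, such that:
\begin{enumerate}[\rm(1)]
\item $f\circ u'=u\circ g$ outside the free pieces of depth $1$;
\item $u=u'$ on $\cK$, and $\bar\partial u=0$ almost everywhere on $\cK$;
\item $u$ is the B\"ottcher identity on $S$ and on the rigid rays;
\item $\lambda$-equivalent tame angles are $\lambda_f$-equivalent.
\end{enumerate}
\end{prop}

If there is no free nest, take $f=g$ and $u=u'=\mathrm{id}$. Otherwise, for $0<s\le1$, let $g_s=\beta_s\circ g\circ\beta_s^{-1}$ be the stretching of $g$ \cite{BH}. The quasiconformal map $\beta_s$ multiplies potentials by $s$, preserves angles, and satisfies $\bar\partial\beta_s=0$ almost everywhere on $K(g)$. Its dilatation is unbounded as $s\to0$. We shall replace $\beta_s^{-1}$ by a map of bounded dilatation that agrees with it on $\beta_s(\cK)$.

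In the planes of $g$ and $g_s$, the regions $S$, $Y^0$, $Y^+$ are defined by the same formulas as before.

\subsection{Choice of constants}
All choices in this paragraph are made in the plane of $g$. Let $k_0$ be the largest preperiod of a point of $Z$, and let $k(\sigma)$ be the preperiod of the tip of a corner $\sigma$.

Let $w$ range over the escaping critical values of $g$. Their nests are not eventually periodic. So there is $n_0\ge1$ such that no point $g^i(w)$, $i\le k_0$, lies in the piece of depth $n_0$ of a corner at $Z$. Identify $Y^+$ conformally with $\D$ for each free piece $Y$ of depth $1$. Its tips determine a constant $\eta_0$ in the Key Lemma.

For each corner $\sigma$ at $Z$ we choose an open set $O_\sigma$. If $\sigma$ is periodic, $O_\sigma$ is its piece of depth $n_0$. Otherwise, by induction on $k(\sigma)$, let $O_\sigma$ be a neighborhood of the tip in that piece, small enough that $g(O_\sigma)\subset O_{g\sigma}$. If $\sigma$ is a corner of a free piece $Y$ of depth $1$, we also require $O_\sigma\cap Y^+$ to lie within distance $\eta_0$ of the tip.

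For each such $Y$, put $X=g(Y)$. Choose a closed disk $\Delta\subset X^+$ whose interior contains $w$ and the closure of $X^0\setminus\bigcup O_\sigma$. Then choose $\eta$ so that, for each corner $\sigma$ of $Y$, the $\eta$-neighborhood of its tip in $Y^+$ is mapped into $O_{g\sigma}\setminus\Delta$.

Write $w_s=\beta_s(w)$. We take $s$ so small that the points $g_s^i(w_s)$, $i\le k_0$, lie in $g_s^{-1}(E)$.

\subsection{The pull-back argument}
Call a quasiconformal homeomorphism $h$ from the plane of $g_s$ to the plane of $g$ \emph{admissible} if the following hold.
\begin{enumerate}[\rm(H1)]
\item It is the B\"ottcher identity on $S$, and it maps each rigid ray onto the ray with the same angle.
\item It is isotopic to $\beta_s^{-1}$ relative to $\beta_s(\cK)$, through maps that respect the rays with angles in $\Theta$.
\item $h(g_s^i(w_s))\notin O_\sigma$ whenever $i+k(\sigma)\le k_0$.
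\end{enumerate}

\begin{lem}\label{l:pull}
There is a constant $K_0$, independent of $s$, such that every admissible $h$ gives rise to an admissible $h'$ with the following properties. Outside the free sets $Y^+$,
\[
g\circ h'=h\circ g_s .
\]
On the collars $Y^+\setminus Y^0$ of the free pieces, the dilatation of $h'$ is at most $K_0$. At almost every other point $z$, it equals the dilatation of $h$ at $g_s(z)$.
\end{lem}

\begin{proof}
Outside the free sets $Y^+$, let $h'$ be the lift of $h$ that is the B\"ottcher identity near infinity. On the rigid pieces this lift exists by (H2), since their critical values lie in $\beta_s(\cK)$. Elsewhere the covering is unbranched.

Let $Y$ be a free piece of depth $1$, with image $X$. By (H1) and (H3), the point $h(w_s)$ lies in a fixed compact subset of the interior of $\Delta$. So there is a quasiconformal map $\tau$, supported in $\Delta$ and with uniformly bounded dilatation, such that $\tau(h(w_s))=w$. Both coverings $Y^+\to X^+$ have a single critical point. Hence $\tau\circ h$ lifts to a map $\ell$ between the two copies of $Y^+$, equal to the B\"ottcher identity on the boundary.

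Apply the Key Lemma in the plane of $g$, with
\[
Q=Y^+\cap g^{-1}(X^0\cup\Delta),\qquad A=Y^+\cap g^{-1}(\Delta),
\]
and with $\nu$ the Beltrami coefficient of $\tau^{-1}\circ g$. Put $h'=\Psi\circ\ell$ on $Y^+$.

Since $\ell(Y^0)\subset Q$, on $Y^0$ the map $h'$ has the Beltrami coefficient of $h\circ g_s$. The collar is mapped by $g_s$ into $\overline S$, where $h$ is conformal. So on the collar the dilatation of $h'$ is at most the product of those of $\Psi$ and $\tau$. This defines $K_0$.

Property (H1) for $h'$ follows from \eqref{e:inside} and the definition of rigid angles. For (H2), lift the isotopy over the rigid pieces of depth $1$ and over the rays with angles in $\Theta_1$. Extend it over the other pieces by Alexander's trick.

For periodic $\sigma$, property (H3) follows from (H1), because $O_\sigma$ is bounded by rigid rays. Suppose that $\sigma$ is not periodic, and that $h'(z)\in O_\sigma$, where $z=g_s^i(w_s)$ and $i+k(\sigma)\le k_0$.

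If $z$ is not in a free piece of depth $1$, then $h(g_s(z))=g(h'(z))\in O_{g\sigma}$. If $z$ is in such a piece $Y$, then $z\in Y^0$. By part (2) of the Key Lemma, $\ell(z)$ lies within distance $\eta$ of the tip. So
\[
\tau(h(g_s(z)))=g(\ell(z))\in O_{g\sigma}\setminus\Delta,
\]
and again $h(g_s(z))\in O_{g\sigma}$. In both cases this contradicts (H3) for $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:f}]
Define a map of the plane of $g$ that preserves angles as follows. It is the identity outside $S^-$. It sends the potential $r$ to $sr$ when $r\ge a(t)/s$. It is affine in $r$ between $\frac34a(t)$ and $a(t)/s$. This map is quasiconformal, since $a$ is Lipschitz. Composing it with $\beta_s^{-1}$ gives an admissible map $h_0$, with $\bar\partial h_0=0$ almost everywhere on $K(g_s)$.

Put $h_{n+1}=h_n'$. By Lemma~\ref{l:pull}, the dilatations of the $h_n$ are bounded by a constant depending on $s$. The collars consist of escaping points, so $\bar\partial h_n=0$ almost everywhere on $K(g_s)$. Every other orbit eventually enters $S$. Hence, at almost every point, the dilatation of $h_n$ is at most $K_0$ for all large $n$. Also, $h_n$ is the B\"ottcher identity on the rigid rays above potential $\rho d^{-n}$.

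Pass to a subsequence along which $h_n^{-1}\to u_s$ and $h_{n+1}^{-1}\to u'_s$. The dilatation of a limit of uniformly quasiconformal maps is almost everywhere at most the upper limit of the dilatations \cite[IV.5]{LV}. So $u_s$ and $u_s'$ are $K_0$-quasiconformal. They satisfy (1), (2) and (3), with $g_s$ in place of $f$.

Now let $s\to0$ along a subsequence for which $g_s\to f$, $u_s\to u$ and $u_s'\to u'$. The critical potentials tend to zero, so $f$ has connected Julia set. Properties (1), (2) and (3) pass to the limit.

By (3), each closed rigid ray of $g_s$, parametrized by potential, converges locally uniformly to the closed ray of $f$. This property passes to iterated preimages, because the components of the preimage of a small disk are uniformly small. Thus the landing points of all tame rays converge. Property (4) now follows from Proposition~\ref{p:g}(1).
\end{proof}

\section{Existence of the tuning}

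We finish the proof of Theorem~\ref{A} by checking that the polynomial $f$ of Proposition~\ref{p:f} belongs to $\cR(\lo)$, and that $\chi(f)=P$.

\begin{lem}\label{l:lam}
We have $\lambda_f\supset\lambda\supset\lo$.
\end{lem}

\begin{proof}
Only the $\lambda$-equivalent angles that are not tame remain to be considered. Two such angles have a common nest, whose orbit is finite and contains no critical nest.

Hence there is $N$ such that, for $n\geq N$, the piece of depth $n$ of this nest is mapped univalently by $f_*^{n-N}$ onto a piece of depth $N$. Its angles therefore form a bounded number of arcs, of total length at most $d^{N-n}$. The closed arcs decrease to a finite set $A$ that contains the two given angles.

The sets $A$ obtained along the orbit of the nest form a finite forward invariant set, so their angles are rational. Consecutive angles of $A$ are limits of $\lambda$-equivalent pairs in $\bigcup\Theta_n$. These pairs belong to $\lambda_f$, which is a closed equivalence relation. So $A$ lies in one $\lambda_f$-class.
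\end{proof}

Put $\varphi_v=u\circ\zeta_v$ and $\varphi'_v=u'\circ\zeta'_v$, and let $K^f_v=u(\hat K_v)$. By Propositions \ref{p:g} and \ref{p:f},
\begin{equation}\label{e:pseudo}
f\circ\varphi_v'=\varphi_{m_dv}\circ P_v\quad\text{near }K(P,v).
\end{equation}
On $K(P,v)$ we have $\varphi_v=\varphi'_v$, and $\bar\partial\varphi_v=0$ almost everywhere.

\begin{lem}\label{l:pl}
The sets $K^f_v$, $v\in V$, form the filled Julia set of a polynomial-like restriction of $f$ with degrees $\delta(v)$. When marked by the images of the zero rays under the maps $\varphi_v$, this restriction has straightening $P$.
\end{lem}

\begin{proof}
By \eqref{e:pseudo}, $K_v^f$ is a component of $f^{-1}(K^f_{m_dv})$. Uniformizing the complements and reflecting, we obtain real analytic circle coverings $e_v$ of degrees $\delta(v)$.

The maps $\varphi_v$ and $\varphi'_v$ induce the same quasisymmetric map of prime ends. Indeed, $\varphi_v^{-1}\circ\varphi_v'$ fixes $K(P,v)$ pointwise. If it moved a prime end, it would move an arc of them. Two nearby rays in this arc with distinct landing points would then give two crossing pairs of rays, each pair landing together. This is impossible.

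Thus $(e_v)$ is quasisymmetrically conjugate to the family of power maps. By H\"older continuity, the components of the $n$th preimage of an arc under a return map are exponentially small. So the inverse branches have bounded distortion, and the return maps are expanding. Thin annuli about the circles now give the polynomial-like restriction.

Let $P'$ be its straightening for the given marking, with hybrid conjugacy $\psi'$. The maps $\psi'_v\circ\varphi_v$ conjugate $P$ to $P'$ on $K(P)$, where their $\bar\partial$-derivative vanishes almost everywhere. On prime ends they commute with the power maps and fix the angle $0$, so they induce the identity.

By the gluing argument in the proof of \cite[Proposition 6]{DH}, their restrictions to $K(P)$ combine with the B\"ottcher identity to form a fiberwise conformal conjugacy. It is tangent to the identity at infinity. Hence $P'=P$.
\end{proof}

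\begin{proof}[Proof of Theorem~\ref{A}]
Necessity was proved in Section~\ref{s:obs}. For sufficiency, it remains to identify the sets $K^f_v$ and the marking.

By Propositions \ref{p:g}(4) and \ref{p:f}(3), for rational $\theta\in\overline v$ the curve $\varphi_v^{-1}(R_f(\theta))$ converges to the prime end $\pi_v(\theta)$. So the marking in Lemma~\ref{l:pl} is the one determined by the internal angle system. It also follows that the landing points of these rays are dense in $\partial K^f_v$. Hence $K_v^f\subset K_f(v)$.

The same propositions give a homeomorphism $\C\setminus K_v\to\C\setminus K^f_v$ that is the B\"ottcher identity near infinity and on these rays. By continuity, it is the B\"ottcher identity on all rays with angles in $\overline v$.

The complement of $K_v$ is the union of these rays and of the open sectors cut off by the holes of $v$. The homeomorphism carries each such sector into the corresponding sector for $f$, which is disjoint from $K_f(v)$. Therefore $K_f(v)\subset K^f_v$.

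Thus $f\in\cR(\lo)$, and $\chi(f)=P$.
\end{proof}

\end{document}
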